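\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}

\begin{document}
\title[Simple spectrum without approximate transitivity]{A transformation with simple spectrum which is not approximately transitive}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct an ergodic probability preserving transformation with
simple singular spectrum which is not approximately transitive, and
hence is not of funny rank one. More generally, a transformation with
simple singular spectrum can have any prescribed funny rank and AT
rank $m$, $2\leqslant m\leqslant\infty$.
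\end{abstract}
\maketitle

\section{Introduction}
Funny rank one, a notion due to Thouvenot and Ferenczi \cite{F1}, is
obtained from rank one by allowing towers indexed by arbitrary finite
sets of integers. It implies simple spectrum. A transformation with
simple spectrum need not be of rank one \cite{dJ}, or even of local
rank one \cite{LS}. Whether it must be of funny rank one is a
long-standing question; see \cite{F2} and the discussions in
\cite{AL2} and \cite[Section 7]{KL}.

A weaker property is approximate transitivity (AT), by which Connes
and Woods \cite{CW} characterized the flows of weights of ITPFI
factors. Dooley and Quas \cite{DQ} proved that the Thue--Morse system
is AT, and gave zero entropy transformations which are not. El
Abdalaoui and Lema\'nczyk \cite{AL1} found a spectral obstruction to
AT and further examples. The non-AT examples in these two papers have
a Lebesgue component in their spectrum. In \cite{AL2}, El Abdalaoui
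and Lema\'nczyk obtained non-AT actions with simple spectrum for some
countable abelian torsion groups, thus answering the above question
for those groups. Their method needs an absolutely continuous spectral
component, and for Morse extensions of $\Z$-odometers this is a
problem about flat polynomials with coefficients $\pm1$ \cite{G}. A
transformation with simple Lebesgue spectrum has recently been
announced in \cite{O}. We do not know whether it is AT, and we make no
use of it.

In this paper we answer the question for a single transformation, in
the negative. We show that some two-point extension of the dyadic
odometer has simple singular spectrum and is not AT. It has rank two,
which is the smallest possible value. In fact, for each
$m\in\{2,3,\ldots,\infty\}$ we find a transformation with simple
singular spectrum whose rank, funny rank and AT rank all equal $m$
(Theorem \ref{main}).

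The idea comes from Munteanu's paper \cite{M}, which builds on an
example of Giordano and Handelman \cite{GH}. There the digits of a
product odometer carry labels $0$ and $1$, and the tail relation is
cut in two by the parity of the sum of the labels. Approximate
transitivity of the associated flow is lost, but Krieger's property A
survives. We use the same construction with simple spectrum in the
place of property A, taking the measure uniform and the labels random.
To disprove AT, we replace the $L^2$ bound of \cite{AL1} by an
inequality of Hausdorff--Young type from $\ell^{4/3}$ to $L^4$, with
constant close to $1$. Unlike an $L^2$ bound, it can hold when the
spectrum is singular.

Section 2 contains the definitions. In Section 3 we construct the
transformation $T$ and prove the inequality. We determine the spectrum
of $T$ in Section 4 and its AT rank in Section 5.

\section{Preliminaries}
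Let $T$ be an invertible measure preserving transformation of a
Lebesgue probability space $(X,\mu)$.

\begin{definition}
(1) $T$ has \emph{funny rank at most $n$} if, for every finite
partition of $X$ and every $\varepsilon>0$, there are measurable sets
$F_1,\ldots,F_n$ and finite sets $\Lambda_1,\ldots,\Lambda_n\subset\Z$
with the following properties: the sets $T^jF_i$, $j\in\Lambda_i$, are
pairwise disjoint, and each atom of the partition is within
$\varepsilon$ in measure of a union of some of them. If the
$\Lambda_i$ can be taken to be intervals, $T$ has \emph{rank at most
$n$}.

(2) (\cite{CW}, \cite{GH}) $T$ is \emph{AT$(n)$} if, for every finite
family $(u_c)$ in $L^1_+(X)$ and every $\varepsilon>0$, there are
$f_1,\ldots,f_n\in L^1_+(X)$ and finitely supported functions
$\lambda_{i,c}:\Z\rightarrow[0,\infty)$ such that
\[\sum_c\Big\|u_c-\sum_{i=1}^n\sum_{j\in\Z}\lambda_{i,c}(j)\,
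f_i\circ T^{-j}\Big\|_1<\varepsilon.\]
AT means AT$(1)$.
\end{definition}

The rank, the funny rank and the AT rank are the least admissible
values of $n$, or $\infty$ if there is none. Approximation by simple
functions gives
\begin{equation}\label{ranks}
\text{AT rank}\leqslant\text{funny rank}\leqslant\text{rank}.
\end{equation}

We write $\T$ for the unit circle, $dz$ for its Haar probability
measure, and $Uf=f\circ T^{-1}$. The spectral measure $\sigma_f$ of
$f\in L^2(X)$ is given by $\int z^j\,d\sigma_f=\langle U^jf,f\rangle$,
so that $\sigma_{P(U)f}=|P|^2\sigma_f$ for every polynomial $P$. We
use two standard facts. A unitary operator has simple spectrum if it
has an increasing sequence of cyclic subspaces with dense union. A
direct sum of operators with simple spectra and mutually singular
maximal spectral types has simple spectrum. Two measures
$\sigma,\sigma'$ are mutually singular exactly when their affinity
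$\int\sqrt{d\sigma\,d\sigma'}$ is zero.

We also need the bounded differences inequality \cite{McD}. Let $Z$ be
a complex function of $r$ independent random variables, which changes
by at most $c$ when one of them is changed. Then
\begin{equation}\label{bd}
\mathbb{P}(|Z-\E Z|>s)\leqslant4\exp\big(-s^2/(rc^2)\big).
\end{equation}

Functions on $\Z$ are complex valued and finitely supported, and
$\check F(j)=F(-j)$. The constants implied by $O(\cdot)$ are absolute.

\section{Construction of a transformation T}
Let $G$ be a non-trivial closed subgroup of $\T$. A \emph{block} of
length $N$ is a function $t$ on $\Z$ which takes values in $G$ on
$\{0,\ldots,N-1\}$ and vanishes elsewhere. In a \emph{random block}
these $N$ values are independent and Haar distributed.

Fix an integer $n_0\geqslant1$ and put $N_n=2^{n_0+n}$, $h_0=1$ and
$h_n=N_1\cdots N_n$. Let $S$ be the odometer on
$\Omega=\prod_{n\geqslant1}\{0,\ldots,N_n-1\}$, with the uniform
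product measure. It is isomorphic to the dyadic odometer.

\begin{definition}\label{defT}
Let $t_n$ be a block of length $N_n$, for $n\geqslant1$. On
$X=\Omega\times G$, with the product $\mu$ of the two Haar measures,
set
\[T(x,\gamma)=\Big(Sx,\ \gamma\prod_{n\geqslant1}
t_n((Sx)_n)\overline{t_n(x_n)}\Big),\qquad \varphi(x,\gamma)=\gamma.\]
For almost every $x$, only finitely many factors differ from $1$.
\end{definition}

For $G=\{\pm1\}$ this is the model of a generalized Morse system
\cite{Ke}. Write $t_n=(-1)^{\pi_n}$ in this case. Up to a null set,
$(x,1)$ and $(y,1)$ lie in the same orbit if and only if $x$ and $y$
agree eventually and $\sum_n(\pi_n(x_n)-\pi_n(y_n))$ is even. This is
the form of the relation studied in \cite{M}.

Put $\ell_n(x)=\sum_{k\leqslant n}x_kh_{k-1}$. Define a block $w_n$ of
length $h_n$ by $w_n(\ell_n(x))=\prod_{k\leqslant n}t_k(x_k)$. If
$0\leqslant\ell_n(x)+j<h_n$, then
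\begin{equation}\label{tower}
T^j(x,\gamma)=\big(S^jx,\ \gamma\,\overline{w_n(\ell_n(x))}\,
w_n(\ell_n(x)+j)\big).
\end{equation}
When $G$ is finite, the sets $\{\ell_n(x)=u,\ \gamma=a\}$ therefore
form $|G|$ towers of height $h_n$. These partitions increase and
generate, so $T$ has rank at most $|G|$.

We first study a single block of length $N$. Let
\[K=\lceil N^{1/5}\rceil,\qquad d=\lfloor N^{1/25}\rfloor,\qquad
I_k=[kN,(k+1)N)\cap\Z.\]

\begin{lemma}\label{good}
With probability $1-O(1/N)$, a random block $t$ of length $N$ has the
following properties.
\begin{enumerate}
\item[(a)] Suppose that some value occurs exactly once among the
integers $y_1,\ldots,y_4$, and that $J$ is an interval with
$J-y_i\subseteq I_0$ for all $i$. Then
\[\Big|\sum_{u\in J}t(u-y_1)t(u-y_2)\overline{t(u-y_3)t(u-y_4)}\Big|
\leqslant\sqrt N\log N.\]
\item[(b)] $|\sum_ut(u)z^u|\leqslant\sqrt N\log N$ for all $z\in\T$.
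\item[(c)] Suppose that $x_1,\ldots,x_d,y_1,\ldots,y_d\in I_{-1}\cup I_0$
and that the $d^2$ differences $x_i-y_j$ are distinct. If
$|\alpha_i|,|\beta_j|\leqslant1$, then
\[\Big|\sum_{i,j}\alpha_i\beta_j\,t(x_i-y_j)\Big|\leqslant4d^{3/2}\log N.\]
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $N$ is large. All the sums have mean zero. Up to
translation there are at most $N^5$ sums in (a). By (\ref{bd}) with
$r=N$ and $c=8$, each violates the bound with probability at most
$4\exp(-\log^2N/64)$.

In (b), apply (\ref{bd}) with $s=\frac12\sqrt N\log N$ at the roots of
unity of order $N^2$. This suffices, because the derivative of the
polynomial is bounded by $N^2$.

In (c), by separating real and imaginary parts and using convexity, it
is enough to prove the bound $d^{3/2}\log N$ for
$\alpha_i,\beta_j\in\{\pm1\}$. There are at most $(4N)^{2d}$ such
sums. By (\ref{bd}) with $r=d^2$ and $c=2$, each violates this bound
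with probability at most $4\exp(-d\log^2N/4)$.
\end{proof}

We call a block \emph{good} if it satisfies (a), (b) and (c). The
carries between digits are handled by the mixed norm
\[[F]_N=\Big(\sum_{y=0}^{N-1}\Big(\sum_{k\in\Z}|F(y+kN)|^4\Big)^{1/3}\Big)^{3/4}.\]
Put $\omega_F(u)=\sum_{u-N<y\leqslant u}|F(y)|^{4/3}$. For fixed $u$,
the intervals $(u+kN-N,u+kN]$ partition $\Z$, and each contains every
residue modulo $N$ once. Hence
\begin{equation}\label{omega}
\sum_k\omega_F(u+kN)=\|F\|_{4/3}^{4/3},\qquad
\sum_k\omega_F(u+kN)^3\leqslant[F]_N^4,
\end{equation}
where the second relation is Minkowski's inequality in $\ell^3$.

Call $F$ \emph{sparse} if any $N$ consecutive integers contain at most
$2K$ points of its support.

\begin{lemma}\label{sparse}
Let $t$ be good, let $F$ be sparse, and put
$D=(N+80K^2\sqrt N\log N)^{1/4}$. Then
\begin{gather}
\|t*F\|_4\leqslant D\,[F]_N,\label{s1}\\
\Big(\sum_{y=0}^{N-1}\Big(\sum_k|(t*F)(y+kN)|^{4/3}\Big)^3\Big)^{1/4}
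\leqslant D\,\|F\|_{4/3}.\label{s2}
\end{gather}
\end{lemma}

\begin{proof}
Cut $\Z$ at the multiples of $N$ and at the points $y$ and $y+N$, for
$y\in\operatorname{supp}F$. Each $I_k$ is divided into at most $5K$
intervals $J$. On such an interval, the set
$Y=\operatorname{supp}F\cap(u-N,u]$ does not depend on $u$. It has at
most $2K$ elements, and $\omega_F$ has a constant value $\omega_J$ on
$J$.

Expand $\sum_{u\in J}|(t*F)(u)|^4$ as a sum over quadruples in $Y^4$,
and write $b_y=|F(y)|^{4/3}$. The quadruples in which no value occurs
exactly once contribute at most
\[|J|\Big(\sum_yb_y^3+3\sum_{y\neq y'}(b_yb_{y'})^{3/2}\Big)
\leqslant|J|\Big(\sum_yb_y^3+3\sum_{y\neq y'}b_y^2b_{y'}\Big)
\leqslant|J|\,\omega_J^3.\]
By (a) and H\"older's inequality, the others contribute at most
\[\sqrt N\log N\Big(\sum_{y\in Y}|F(y)|\Big)^4
\leqslant2K\sqrt N\log N\,\omega_J^3.\]
Thus
\begin{equation}\label{piece}
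\sum_{u\in J}|(t*F)(u)|^4\leqslant\big(|J|+2K\sqrt N\log N\big)\,\omega_J^3.
\end{equation}
If $J\subseteq I_k$, then
$\omega_J\leqslant\omega_F(kN-1)+\omega_F(kN+N-1)$. So (\ref{omega})
gives
\[\sum_J|J|\,\omega_J^3\leqslant N[F]_N^4,\qquad
\sum_J\omega_J^3\leqslant40K[F]_N^4.\]
Summing (\ref{piece}) over $J$, we obtain (\ref{s1}).

For (\ref{s2}) we may assume that $\|F\|_{4/3}=1$. For each $y$, the
numbers $\omega_F(y+kN)$ then sum to $1$, and Jensen's inequality
gives
\[\Big(\sum_k|(t*F)(y+kN)|^{4/3}\Big)^3\leqslant
\sum_k\frac{|(t*F)(y+kN)|^4}{\omega_F(y+kN)^2}.\]
Here we omit the points where $\omega_F$ vanishes, since $t*F$ vanishes
there too. By (\ref{piece}), the sum of the right side over
$0\leqslant y<N$ is at most $\sum_J(|J|+2K\sqrt N\log N)\omega_J$.
Finally, $\sum_J|J|\omega_J=N$ and $\sum_J\omega_J\leqslant10K$.
\end{proof}

Functions which are spread out are treated through the bilinear form
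\[B(F,H)=\sum_{x,y}t(x-y)F(y)H(x)=\sum_x(t*F)(x)H(x).\]
The next lemma is a discrepancy estimate of a kind familiar for random
Cayley graphs; compare \cite{KS}.

\begin{lemma}\label{spread}
Let $t$ be good and $K\leqslant p,q\leqslant N$. Suppose that $F$ is
supported on at most $p$ points of $I_{k'}$, where $k'\in\{k-1,k\}$,
that $H$ is supported on at most $q$ points of $I_k$, and that
$|F|,|H|\leqslant1$. Then
\[|B(F,H)|=O\big(N^{6/25}\log N\big)\,(pq)^{3/4}.\]
\end{lemma}

\begin{proof}
We may assume that $k=0$. If $pq\geqslant N^{26/25}$, then (b) and
Plancherel's theorem give
\[|B(F,H)|\leqslant\sqrt N\log N\,\sqrt{pq}
\leqslant N^{6/25}\log N\,(pq)^{3/4}.\]

Suppose that $pq<N^{26/25}$. Enlarge the supports, inside $I_{k'}$ and
$I_0$, to sets of exactly $p$ and $q$ points. Choose $y_1,\ldots,y_d$
from the first set and $x_1,\ldots,x_d$ from the second, uniformly and
independently. The random variable
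\[d^{-2}\sum_{i,j}H(x_i)F(y_j)\,t(x_i-y_j)\]
is bounded by $1$ and has mean $B(F,H)/(pq)$. For $(i,j)\neq(i',j')$,
the event $x_i-y_j=x_{i'}-y_{j'}$ has probability at most $1/K$.
Hence (c) gives
\[\frac{|B(F,H)|}{pq}\leqslant4d^{-1/2}\log N+\frac{d^4}{K}
=O\big(N^{-1/50}\log N\big).\]
Since $(pq)^{1/4}<N^{13/50}$, the lemma follows.
\end{proof}

\begin{lemma}\label{block}
If $N$ exceeds an absolute constant and $t$ is a good block of length
$N$, then for every $F$
\[\|t*F\|_4\leqslant\big(1+N^{-1/200}\big)N^{1/4}\,[F]_N.\]
\end{lemma}

\begin{proof}
By duality, it is enough to bound $B(F,H)$ when
$[F]_N=\|H\|_{4/3}=1$. Put $a_k=\|F1_{I_k}\|_{4/3}$ and
$b_k=\|H1_{I_k}\|_{4/3}$. By (\ref{omega}) we have
$\sum_ka_k^4\leqslant1$, so
\begin{equation}\label{ab}
\sum_k(a_{k-1}+a_k)b_k\leqslant2.
\end{equation}
Note that $t(x-y)=0$ for $x\in I_k$ unless $y\in I_{k-1}\cup I_k$.

In each $I_k$, order the values of $F$ by decreasing modulus. Let $F'$
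retain the first $K$ of them, and put $F''=F-F'$. Split $H=H'+H''$ in
the same way. The functions $F'$ and $\check H'$ are sparse.

By (\ref{s1}), $|B(F',H'')|\leqslant D[F']_N\|H''\|_{4/3}$. Next,
\[B(F'',H')=\sum_yF''(y)\,(t*\check H')(-y).\]
Apply H\"older's inequality first within each residue class modulo $N$
and then over the classes. By (\ref{s2}), this gives
$|B(F'',H')|\leqslant D[F'']_N\|H'\|_{4/3}$. Since $F'$ and $F''$ have
disjoint supports, the reverse Minkowski inequality for the exponent
$1/3$ yields $[F']_N^4+[F'']_N^4\leqslant1$. Also
$\|H'\|_{4/3}^{4/3}+\|H''\|_{4/3}^{4/3}=1$. One more application of
H\"older's inequality shows that
\begin{equation}\label{b1}
|B(F',H'')|+|B(F'',H')|\leqslant D
=N^{1/4}\big(1+O(N^{-1/10}\log N)\big).
\end{equation}

We have $\|F'1_{I_k}\|_1\leqslant K^{1/4}a_k$ and
$\|H'1_{I_k}\|_1\leqslant K^{1/4}b_k$. So, by (\ref{ab}),
\begin{equation}\label{b2}
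|B(F',H')|\leqslant2K^{1/2}.
\end{equation}

Finally, divide $F''1_{I_k}$ into $O(\log N)$ parts, by grouping the
values whose position in the ordering lies in $(p,2p]$, for
$p=K,2K,4K,\ldots$ and $p<N$. Such a part has at most $p$ non-zero
values, each of modulus at most $p^{-3/4}a_k$. Do the same for $H''$.
Lemma \ref{spread} and (\ref{ab}) give
\begin{equation}\label{b3}
|B(F'',H'')|=O\big(N^{6/25}\log^3N\big).
\end{equation}
As $6/25=1/4-1/100$, the lemma follows from (\ref{b1}), (\ref{b2}) and
(\ref{b3}).
\end{proof}

From now on, the blocks $t_n$ in Definition \ref{defT} are independent
random blocks. We combine them by an induction with mixed norms, in
the manner of the Bonami--Beckner tensorization argument \cite{Be}.

\begin{lemma}\label{HY}
Almost surely, for every non-trivial character $\chi$ of $G$ there is
$C_\chi<\infty$ such that, for all $g$,
\begin{equation}\label{hy}
\Big\|\sum_jg(j)\,\chi\circ\varphi\circ T^j\Big\|_{L^4(X)}
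\leqslant C_\chi\|g\|_{4/3}.
\end{equation}
Given $C>1$, if $n_0$ is large enough, then with probability at least
$1/2$ one can take $C_\chi=C$ for the character $\chi(\gamma)=\gamma$.
\end{lemma}

\begin{proof}
First let $\chi(\gamma)=\gamma$. Let $c_n$ be the least constant such
that $\|t_n*F\|_4\leqslant c_nN_n^{1/4}[F]_{N_n}$ for all $F$. It is
finite, because $\|F\|_4\leqslant[F]_{N_n}$.

Fix $n$. For $k\leqslant n$, let $v_k$ be the block formed from
$t_k,\ldots,t_n$ in the way that $w_n$ is formed from
$t_1,\ldots,t_n$, and let $v_{n+1}=\delta_0$. Let $M_k$ be the norm of
convolution by $v_k$ from $\ell^{4/3}$ to $\ell^4$, so that
$M_{n+1}=1$. We have $v_k=t_k*\tilde v$, where
$\tilde v(N_ku)=v_{k+1}(u)$ and $\tilde v$ vanishes off $N_k\Z$. For
$0\leqslant y<N_k$, put $g_y(u)=g(y+N_ku)$. Then
$(\tilde v*g)(y+N_ku)=(v_{k+1}*g_y)(u)$, and therefore
\[[\tilde v*g]_{N_k}\leqslant M_{k+1}
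\Big(\sum_y\|g_y\|_{4/3}^{4/3}\Big)^{3/4}=M_{k+1}\|g\|_{4/3}.\]
It follows that $M_k\leqslant c_kN_k^{1/4}M_{k+1}$. Since $v_1=w_n$,
\[\|w_n*g\|_4\leqslant c_1\cdots c_n\,h_n^{1/4}\|g\|_{4/3}.\]

Let $g$ be supported in $[-L,L]$. By (\ref{tower}), the modulus of
$\sum_jg(j)\varphi(T^j(x,\gamma))$ equals $|(w_n*\check g)(\ell_n(x))|$
whenever $L\leqslant\ell_n(x)<h_n-L$. As $\ell_n$ is uniformly
distributed,
\[\Big\|\sum_jg(j)\,\varphi\circ T^j\Big\|_4^4\leqslant
(c_1\cdots c_n)^4\|g\|_{4/3}^4+\frac{2L}{h_n}\|g\|_1^4.\]
Letting $n\rightarrow\infty$, we obtain (\ref{hy}) with the constant
$\sup_nc_1\cdots c_n$.

By Lemmas \ref{good} and \ref{block}, $c_n\leqslant1+N_n^{-1/200}$
with probability $1-O(1/N_n)$. The Borel--Cantelli lemma shows that
the constant is almost surely finite. Since $N_n=2^{n_0+n}$, it is at
most $C$ with probability at least $1/2$ once $n_0$ is large.

For a general non-trivial $\chi$, apply the same argument to the
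blocks with values $\chi(t_n(u))$, which are random blocks for the
group $\chi(G)$. There are only countably many characters.
\end{proof}

\section{T has simple singular spectrum}
The decomposition by characters below is classical for Morse systems.
The use of random Riesz products to prove singularity follows Bourgain
\cite{Bo}.

\begin{theorem}\label{spec}
Almost surely, $T$ is ergodic and has simple singular spectrum.
\end{theorem}

\begin{proof}
We have $L^2(X)=\bigoplus_\chi\mathcal H_\chi$, where the invariant
subspace $\mathcal H_\chi$ consists of the functions
$f(x)\chi(\gamma)$. On the subspace of the trivial character, $U$ is
the Koopman operator of the odometer, with simple discrete spectrum.

Let $\chi$ be non-trivial, and consider the unit vectors
\[e_{n,\chi}(x,\gamma)=h_n^{1/2}\,1_{\{\ell_n(x)=0\}}\,\chi(\gamma).\]
By (\ref{tower}), for $0\leqslant u<h_n$,
\begin{equation}\label{levels}
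(U^ue_{n,\chi})(x,\gamma)=h_n^{1/2}\,
\chi\big(w_n(0)\overline{w_n(u)}\big)\,1_{\{\ell_n(x)=u\}}\,\chi(\gamma).
\end{equation}
So the cyclic subspaces of the $e_{n,\chi}$ increase and have dense
union in $\mathcal H_\chi$. Hence $U$ has simple spectrum on
$\mathcal H_\chi$. Let $\sigma_\chi$ and $\sigma_{n,\chi}$ be the
spectral measures of $\chi\circ\varphi$ and $e_{n,\chi}$, and put
\[P_{k,\chi}(z)=N_k^{-1/2}\sum_{u=0}^{N_k-1}\chi(t_k(u))z^u,\qquad
W_{n,\chi}(z)=\prod_{k=1}^nP_{k,\chi}(z^{h_{k-1}}).\]
By (\ref{levels}), $\chi\circ\varphi$ equals $W_{n,\chi}(U)e_{n,\chi}$
up to a constant of modulus one. Thus
\begin{equation}\label{riesz}
\sigma_\chi=|W_{n,\chi}|^2\,\sigma_{n,\chi}.
\end{equation}

Pairing the sum in (\ref{hy}) with $\chi\circ\varphi$ shows that the
Fourier coefficients of $\sigma_\chi$ belong to $\ell^4$. In
particular $\sigma_\chi$ has no atoms. The space $\mathcal H_\chi$ is
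spanned by the products of $\chi\circ\varphi$ with eigenfunctions of
$S$, and their spectral measures are rotations of $\sigma_\chi$. So
the spectrum on $\mathcal H_\chi$ is continuous, and it follows that
$T$ is ergodic. As $W_{n,\chi}$ has finitely many zeros, (\ref{riesz})
now shows that $\sigma_{n,\chi}$ is equivalent to $\sigma_\chi$. Hence
$\sigma_\chi$ is the maximal spectral type on $\mathcal H_\chi$.

It remains to prove that, for distinct non-trivial characters $\chi$
and $\chi'$, almost surely $\sigma_\chi\perp\sigma_{\chi'}$ and
$\sigma_\chi\perp dz$. The $j$th Fourier coefficient of
$\sigma_{n,\chi}$ vanishes unless $h_n$ divides $j$, and in that case
it is the average over $\{\ell_n(x)=0\}$ of
\[\chi\Big(\prod_{k>n}t_k((S^{-j}x)_k)\overline{t_k(x_k)}\Big).\]
Therefore $\sigma_{n,\chi}$ is independent of $t_1,\ldots,t_n$. For
$j\neq0$ the displayed expression has mean zero, so
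$\E\sigma_{n,\chi}=dz$. By (\ref{riesz}), the affinity of
$\sigma_\chi$ and $\sigma_{\chi'}$ is at most
$\frac12\int|W_{n,\chi}W_{n,\chi'}|\,d(\sigma_{n,\chi}+\sigma_{n,\chi'})$.
Taking expectations, and arguing in the same way for $dz$, we get
\begin{align}
\E\int\sqrt{d\sigma_\chi\,d\sigma_{\chi'}}&\leqslant
\int\prod_{k=1}^n\E\big|P_{k,\chi}(z^{h_{k-1}})P_{k,\chi'}(z^{h_{k-1}})\big|\,dz,
\label{aff1}\\
\E\int\sqrt{d\sigma_\chi\,dz}&\leqslant
\int\prod_{k=1}^n\E\big|P_{k,\chi}(z^{h_{k-1}})\big|\,dz.\label{aff2}
\end{align}
Every factor is at most $1$, by the Cauchy--Schwarz inequality.

Let $\rho_k(z)=N_k^{-1}|\sum_{0\leqslant u<N_k}z^{2uh_{k-1}}|$. Since
$\int\rho_k^2\,dz=1/N_k$ is summable, $\rho_k(z)\rightarrow0$ for
almost every $z$. Fix such a $z$, and write
$P=P_{k,\chi}(z^{h_{k-1}})$ and $P'=P_{k,\chi'}(z^{h_{k-1}})$. The
pair $(P,P')$ is a sum of independent centred vectors of size
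$O(N_k^{-1/2})$. Moreover,
\[\E|P|^2=\E|P'|^2=1,\qquad\E P\overline{P'}=0,\qquad
|\E P^2|,\ |\E P'^2|,\ |\E PP'|\leqslant\rho_k(z).\]
By the central limit theorem, $(P,P')$ converges in law, as
$k\rightarrow\infty$, to a pair of independent standard complex
Gaussian variables. The fourth moments are bounded by $3$, so
$\E|PP'|\rightarrow\pi/4$ and $\E|P|\rightarrow\sqrt\pi/2$. Both
limits are less than $1$. By dominated convergence, the right sides of
(\ref{aff1}) and (\ref{aff2}) tend to $0$ as $n\rightarrow\infty$.
\end{proof}

\section{T is not approximately transitive}
We begin with a general obstruction. It is modelled on the necessary
condition of Dooley and Quas \cite{DQ} and on its spectral form in
\cite{AL1}, which treat AT$(1)$ and use a two-element partition.

\begin{lemma}\label{crit}
Let $T$ be an invertible measure preserving transformation of
$(X,\mu)$. Let $(R_\gamma)_{\gamma\in\Gamma}$ be a measure preserving
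action, commuting with $T$, of a subgroup $\Gamma\subset\T$ of finite
order $m$. Suppose that $\varphi:X\rightarrow\T$ satisfies
$\varphi\circ R_\gamma=\gamma\varphi$ for $\gamma\in\Gamma$, and that
\[\Big\|\sum_jg(j)\,\varphi\circ T^j\Big\|_4\leqslant C\|g\|_{4/3}
\quad\text{for all }g.\]
If $T$ is AT$(n)$, then $m\leqslant nC^4$.
\end{lemma}

\begin{proof}
Let $\delta>0$ be small and put $\varepsilon=\delta^3/(4n)$. Choose a
finite partition $(A_c)$ of $X$ and points $\gamma_c\in\T$ such that
$|\varphi-\gamma_c|\leqslant\delta$ on $A_c$. Apply AT$(n)$ to the
functions $1_{A_c}$, normalizing so that $\int f_i\,d\mu=1$. The sum
of all the coefficients exceeds $1-\varepsilon$. Hence for some $i$,
writing $f=f_i$, $\lambda_c=\lambda_{i,c}$ and
$\lambda=\sum_c\lambda_c$, we have
\[a:=\sum_j\lambda(j)\geqslant\frac{1-\varepsilon}{n}\geqslant\frac1{2n}.\]
Put $V_c=\sum_j\lambda_c(j)f\circ T^{-j}$ and $V=\sum_cV_c$. The terms
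belonging to the other indices $i$ are non-negative, so
\begin{equation}\label{under}
\sum_c\int_{X\setminus A_c}V_c\,d\mu<\varepsilon,\qquad
\int(V-1)_+\,d\mu<\varepsilon.
\end{equation}

Let $\nu$ be the probability measure $f\,d\mu$. Choose $M>0$ with
$\nu(f\geqslant M)\geqslant\delta$ and $\nu(f>M)\leqslant\delta$, and
let $J=\{j:\lambda(j)>(1+\delta)/M\}$. If $j\in J$ and
$f(y)\geqslant M$, then $V(T^jy)\geqslant\lambda(j)f(y)>1+\delta$.
Therefore, by (\ref{under}),
\[\delta\sum_{j\in J}\lambda(j)\leqslant
\sum_j\lambda(j)\,\nu(V\circ T^j>1+\delta)
=\int_{\{V>1+\delta\}}V\,d\mu\leqslant\frac{2\varepsilon}{\delta}.\]
It follows that $\sum_{j\in J}\lambda(j)\leqslant\delta a$.

Define $g(j)=\sum_c\overline{\gamma_c}\,\lambda_c(j)$ for $j\notin J$,
and $g(j)=0$ for $j\in J$. Let $\Phi=\sum_jg(j)\varphi\circ T^j$. Since
$\|g\|_1\leqslant a$ and $\|g\|_\infty\leqslant(1+\delta)/M$, we have
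$|\Phi|\leqslant a$ and
\begin{equation}\label{upper}
\|\Phi\|_4^4\leqslant C^4\|g\|_1^3\|g\|_\infty
\leqslant C^4a^3\,\frac{1+\delta}{M}.
\end{equation}

On the other hand, $\int\Phi\,d\nu$ differs by at most $\delta a$ from
$\sum_c\overline{\gamma_c}\int\varphi V_c\,d\mu$. By (\ref{under}),
this last sum differs from $a$ by at most
$\delta a+2\varepsilon\leqslant2\delta a$. Thus
$\int(a-\operatorname{Re}\Phi)\,d\nu\leqslant3\delta a$. So the set
\[E=\{\operatorname{Re}\Phi\geqslant(1-\sqrt\delta)a\}\]
satisfies $\nu(E)\geqslant1-3\sqrt\delta$, and
\[\mu(E)\geqslant\frac{\nu(E\cap\{f\leqslant M\})}{M}
\geqslant\frac{1-4\sqrt\delta}{M}.\]
We have $\Phi\circ R_\gamma=\gamma\Phi$, and
$|\Phi/a-1|^2\leqslant2\sqrt\delta$ on $E$. For small $\delta$ the $m$
sets $R_\gamma E$ are therefore disjoint, and
\begin{equation}\label{lower}
\|\Phi\|_4^4\geqslant m\,a^4(1-\sqrt\delta)^4\,\frac{1-4\sqrt\delta}{M}.
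\end{equation}
Compare (\ref{upper}) with (\ref{lower}), use
$a\geqslant(1-\varepsilon)/n$, and let $\delta\rightarrow0$. This
gives $m\leqslant nC^4$.
\end{proof}

\begin{theorem}\label{main}
For every $m\in\{2,3,\ldots\}\cup\{\infty\}$ there is an ergodic
probability preserving transformation with simple singular spectrum
whose rank, funny rank and AT rank are all equal to $m$. It can be
taken to be an extension of the dyadic odometer by the cyclic group of
order $m$, or by the circle if $m=\infty$.
\end{theorem}

\begin{proof}
The transformation $T$ of Definition \ref{defT} commutes with the maps
$R_\gamma(x,\gamma')=(x,\gamma\gamma')$, $\gamma\in G$, and
$\varphi\circ R_\gamma=\gamma\varphi$.

Let $m$ be finite, and let $G$ be the group of $m$th roots of unity.
Choose $C>1$ with $C^4<m/(m-1)$. By Lemma \ref{HY} and Theorem
\ref{spec}, we can choose $n_0$ and the blocks so that $T$ is ergodic
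with simple singular spectrum, and so that the hypotheses of Lemma
\ref{crit} hold with $\Gamma=G$ and this $C$. If $T$ is AT$(n)$, then
$n\geqslant m/C^4>m-1$. Since the rank of $T$ is at most $m$, the
conclusion follows from (\ref{ranks}).

For $m=\infty$, take $G=\T$. Almost surely $T$ is ergodic with simple
singular spectrum, and Lemma \ref{crit} applies, with one finite
constant $C$, to every finite subgroup of $\T$. So $T$ is not AT$(n)$
for any $n$, and all three ranks are infinite by (\ref{ranks}).
\end{proof}

Taking $m=2$, we obtain the answer to the question of the
introduction.

\begin{corollary}\label{cor}
There is a generalized Morse system with simple singular spectrum
which is not approximately transitive. In particular, simple spectrum
does not imply funny rank one for ergodic probability preserving
transformations.
\end{corollary}

These examples have an odometer factor, so they are not weakly mixing.
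The argument does not decide whether the Thue--Morse system itself,
which is AT, has funny rank one. We end by returning to the setting of
\cite{M}.

\begin{corollary}
There is an ergodic non-singular transformation of type $III_0$, not
of product type, whose associated flow preserves a probability measure
and has simple singular spectrum.
\end{corollary}

\begin{proof}
Consider the flow built under the constant function $1$ over the
transformation $T$ of Corollary \ref{cor}. It is ergodic, aperiodic
and probability preserving. Its Koopman representation is induced from
that of $T$, so its spectrum is simple and singular. A flow built
under a constant function is AT only if its base is AT \cite{CW}, so
this flow is not AT. By Krieger's theorem \cite{Kr}, every properly
ergodic flow is the associated flow of a transformation of type
$III_0$. By \cite{CW}, the associated flow of a transformation of
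product type is AT.
\end{proof}

\end{document}
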